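\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\DD}{D^2_{x,t}}

\begin{document}
\title[Melting time and singular set]{Melting time and singular set in fully nonlinear parabolic obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider time-increasing solutions of the parabolic obstacle problem for a convex fully nonlinear operator, which may depend on $x$. We prove that the free boundary is the graph $t=\tau(x)$ of a semiconcave function whose critical points are exactly the singular points. We deduce that blow-ups are unique, and that the singular set is locally covered by $C^1$ manifolds and has locally finite $(n-1)$-dimensional parabolic Hausdorff measure. In dimensions $n\le4$, the free boundary is smooth at almost every time.
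\end{abstract}
\maketitle

\section{Introduction}
Integrating the temperature in time turns the one-phase Stefan problem into
\[
\partial_tu-\Delta u=-\chi_{\{u>0\}},\qquad u\ge0,\qquad \partial_tu>0\ \text{ in }\{u>0\}.
\]
Caffarelli \cite{Ca} showed that the free boundary $\partial\{u>0\}$ is smooth outside a closed set $\Sigma$ of singular points. Such points do occur, which raises the question:
\[
\text{How large is $\Sigma$, and at how many times does it appear?}
\]
For the heat operator, uniqueness of blow-ups and $C^1$ coverings in space were obtained in \cite{Bl,LM}. Figalli, Ros-Oton and Serra \cite{FRS} proved that $\Sigma$ has parabolic dimension at most $n-1$, and that for $n\le3$ almost every time is free of singular points. Colombo \cite{Co} reached $n=4$. Mart\'inez and Ros-Oton \cite{MR} extended the bound $n-1$ to Lipschitz right-hand sides. All these works rely on monotonicity formulas.

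Here we study
\begin{equation}\label{eq}
\begin{cases}
\partial_tu-F(D^2u,x)=f(x)\chi_{\{u>0\}},\quad u\ge0&\text{in }Q_1\subset\R^{n+1},\\
\partial_tu>0&\text{in }\{u>0\},
\end{cases}
\end{equation}
where no such formula is available. We assume throughout that
\begin{equation}\label{hyp}
\begin{cases}
F\in C^\infty,\quad F(\cdot,x)\text{ is convex and uniformly elliptic},\\
F(O,x)=0,\quad |\nabla_xF(X,x)|\le C(1+|X|),\\
f\in C^\infty,\quad f\le-c_\circ<0.
\end{cases}
\end{equation}
The bound on $\nabla_xF$ is the usual condition for interior estimates.

Audrito and Kukuljan \cite{AK} proved that the free boundary of \eqref{eq} is smooth near regular points. For $F$ independent of $x$, they covered $\Sigma$ locally by an $(n-1)$-dimensional Lipschitz manifold with arbitrarily small slope in space, and bounded by $n-2$ the dimension of almost every time slice. They asked whether blow-ups are unique, whether the covering can be improved, what the parabolic dimension of $\Sigma$ is, and whether the free boundary is generically smooth in the sense of \cite{FRS}. In the elliptic problem with $F=F(D^2u)$ and constant $f$, the first two questions were settled by Savin and Yu \cite{SY}.

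\subsection{General strategy and main results}
We answer the four questions, allowing $F$ to depend on $x$. Our substitute for monotonicity formulas is the estimate
\[
\DD u\ge-K\,\partial_tu\;I
\]
for the full space-time Hessian. It has the following geometric meaning.

\begin{thm}\label{T1}
Let $u$ solve \eqref{eq}--\eqref{hyp}. Near any free boundary point, $\{u>0\}=\{t>\tau(x)\}$, where $\tau-K|x|^2$ is concave for some $K$. The point $(x,\tau(x))$ is singular if and only if $0$ belongs to the superdifferential $\partial^+\tau(x)$. In particular, singular points $(x,t)$, $(y,s)$ in this neighbourhood satisfy
\begin{equation}\label{quad}
|t-s|\le K|x-y|^2 .
\end{equation}
\end{thm}

We call $\tau$ the \emph{melting time}. By Theorem \ref{T1}, the contact set leaves $B_r(x_0)$ within a time $Kr^2$ of a singular point $(x_0,t_0)$. This lets us bound the change of the blow-up polynomial between two scales by the drop of $\sup\partial_tu$, which is summable.

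\begin{thm}\label{T2}
Let $u$ solve \eqref{eq}--\eqref{hyp}. For each $z=(x_0,t_0)\in\Sigma$ there is a matrix $A_z\ge0$, with $F(A_z,x_0)=-f(x_0)$, such that
\[
\big|u-\tfrac12(x-x_0)\cdot A_z(x-x_0)\big|\le Cr^2|\log r|^{-\e_\circ}\quad\text{in }Q_r(z)
\]
for small $r$. Here $C,\e_\circ>0$ are locally uniform in $z$. Let $\Sigma_m=\{z\in\Sigma:\dim\ker A_z=m\}$. Then:
\begin{enumerate}
\item Near a point of $\Sigma_m$, the whole of $\Sigma$ lies in an $m$-dimensional $C^{1,\log^{\e_\circ}}$ submanifold of $\R^{n+1}$, and has finite measure $\cH^m_{\rm par}$. In particular $\cH^{n-1}_{\rm par}(\Sigma)$ is locally finite.
\item $\Sigma_{n-1}$ is locally contained in an $(n-1)$-dimensional $C^{1,\alpha}$ submanifold of $\R^{n+1}$, for some $\alpha>0$.
\end{enumerate}
\end{thm}

The exponent $n-1$ is optimal \cite{FRS}. Strict monotonicity in time cannot be dropped from (1), as stationary solutions show.

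The singular times are the critical values of $\tau$, so estimating them is a problem of Sard type. We show that, off an $(n-2)$-rectifiable subset of $\Sigma$, the free boundary consists of two smooth sheets just before the singular time.

\begin{thm}\label{T3}
Let $n\ge2$ and let $u$ solve \eqref{eq}--\eqref{hyp}. Then $\Sigma=\Sigma^\infty\cup\Sigma^*$, where:
\begin{enumerate}
\item the projection of $\Sigma^\infty$ on the time axis has Hausdorff dimension $0$;
\item $\Sigma^*$ is covered by countably many images of subsets of $\R^{n-2}$ under maps that are Lipschitz for the parabolic distance.
\end{enumerate}
\end{thm}

\begin{cor}\label{C4}
Let $\Sigma^t=\{x:(x,t)\in\Sigma\}$ and $S=\{t:\Sigma^t\ne\emptyset\}$. Then $\dim_{\cH}S=0$ if $n=2$, and $\cH^{(n-2)/2}(S)=0$ if $n\ge3$. In particular, for $n\le4$ the free boundary is $C^\infty$ at almost every time. For $n\ge4$, $\cH^{n-4}(\Sigma^t)=0$ for almost every $t$.
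\end{cor}

To our knowledge, Theorem \ref{T1} is new even for the Stefan problem, and Corollary \ref{C4} is new even for the heat operator with nonconstant $f$. We do not prove that $|S|=0$ for $n\ge5$. As far as we know, this is open for the Stefan problem too.

Several ideas come from earlier work. The ``almost positivity'' barrier is Caffarelli's, and is used throughout \cite{AK}. For the heat operator, the bounds $\partial_{tt}u\ge-C$ and $D^2u\ge-C\partial_tu\,I$ are in \cite[Section 3]{FRS}, and Step 2 of Proposition \ref{conv} follows their proof of the first. Our treatment of the $x$-dependence is in the spirit of Krylov's quasiderivatives \cite{Kr}. Comparison with unconstrained solutions is used in \cite{SY}, and second blow-ups go back to \cite{FS}. The splitting into two sheets in a region $\{t<-|x|^{2+\vartheta}\}$ is from \cite{FRS}, and Theorem \ref{T3} is modelled on \cite{Co}.

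\subsection{Structure of the paper}
Sections \ref{not} and \ref{pre} contain notation and known results. Section \ref{semi} proves the semiconcavity of $\tau$. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{uni}. Section \ref{top} treats the top stratum, and Section \ref{times} the singular times. An estimate for flat solutions is deferred to the appendix.

\section{Notations and definitions}\label{not}
We write $x=(x',x_n)$, $z=(x,t)$, $\pi(z)=x$, and
\[
Q_r=B_r\times(-r^2,r^2),\qquad Q_r^-=B_r\times(-r^2,0].
\]
The symbols $\nabla$ and $D^2$ are spatial, and subscripts denote derivatives. The \emph{order} of a derivative counts $\partial_t$ twice, and $C^{k,\alpha}_p$ are the parabolic H\"older spaces. The measure $\cH^m_{\rm par}$ is the Hausdorff measure for the distance $|x-y|+|t-s|^{1/2}$. We set $F_{ij}=\partial F/\partial X_{ij}$. The Pucci operator $\cM^+$ is chosen so that $F(X+Y,x)-F(X,x)\le\cM^+(Y)$.

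As in \cite{AK}, solutions are locally $W^{2,p}$ in $x$ and $W^{1,p}$ in $t$ for all $p<\infty$, and solve the equation a.e. When the origin is a free boundary point we put
\[
\theta=\partial_tu,\qquad u_r(x,t)=r^{-2}u(rx,r^2t),\qquad M(r)=\sup_{Q_r}\theta .
\]
The function $u_r$ solves the equation \emph{at scale $r$}, that is, with $F(\cdot,rx)$ and $f(rx)$. We also write $\theta$ for the time derivative of whichever solution is under discussion. Constants may depend on $u$, $F$ and $f$.

\section{Preliminaries}\label{pre}
\begin{thm}[{\cite[Theorems 1.1 and 5.1, Lemma 5.4, Proposition 6.1]{AK}}]\label{AK}
The functions $D^2u$ and $\theta$ are locally bounded. Locally uniformly in $z_0\in\partial\{u>0\}$,
\[
\sup_{Q_r^-(z_0)}u\ge cr^2,\qquad\sup_{Q_r(z_0)}\theta\le C|\log r|^{-\e_\circ}.
\]
At each free boundary point, either the rescalings converge to some $c(e\cdot x)_+^2$ (regular point), or all their limits are nonnegative quadratic forms in $x$ (singular point). Regular points form a relatively open set, near which the free boundary is $C^\infty$.
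\end{thm}

In particular $\theta$ is continuous and vanishes on $\{u=0\}$. We freely use the comparison principle and the Harnack, weak Harnack, Evans--Krylov and Schauder estimates \cite{IS,Wa}. We also need the following two facts.

\begin{lem}\label{known}
Let $w$ be a bounded continuous viscosity solution of $w_t-\cM^+(D^2w)\le0$ in $Q_1^-$.
\begin{enumerate}
\item {\rm\cite[Proposition 4.34]{IS}} For each $p>0$, $\sup_{Q_{1/2}^-}w\le C_p\|w_+\|_{L^p(Q_1^-)}$.
\item {\rm\cite[Proposition 3.1]{Da}} There are universal $C,p_0>0$ with the following property. For $\kappa>0$ and every $(x,t)\in Q^-_{1/2}(0,-\frac14)$ outside a set of measure $C(\sup|w|/\kappa)^{p_0}$, there is $\zeta\in\R^n$ such that
\[
w(y,s)\le w(x,t)+\zeta\cdot(y-x)+\kappa(|y-x|^2+t-s)
\]
for all $(y,s)\in Q_1^-$ with $s\le t$.
\end{enumerate}
\end{lem}

Finally, let $b_{z_0}=c_1(|x-x_0|^2+t_0-t)$. We fix $c_1,\delta_0>0$ so that
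\[
\partial_tb_{z_0}-\cM^+(D^2b_{z_0})\ge-c_\circ/2,\qquad b_{z_0}\ge2\delta_0\ \text{ on }\partial_pQ^-_{1/4}(z_0).
\]

\section{Space-time semi-convexity and the melting time}\label{semi}
In this section the origin is a free boundary point. We start with a first order bound; compare \cite[Lemma 9.2]{AK}.

\begin{lem}\label{grad}
There is $L$ such that $|\nabla u|\le L\theta$ in $Q_{1/2}$. For each $\delta>0$ there is $c>0$ such that $\partial_tu_r\ge cr$ in $Q_1\cap\{u_r\ge\delta\}$ for small $r$. In particular $M(r)\ge cr$.
\end{lem}
\begin{proof}
Let $\cL=\partial_t-F_{ij}(D^2u,x)\partial_{ij}$ and let $e$ be a unit vector. In $\{u>0\}$ we have $\cL\theta=0$, $|\cL u_e|\le C$ and, by convexity, $\cL u\le-c_\circ$. For $z_0\in Q_{1/2}$ and $C_*$ large,
\[
L\theta-u_e+C_*(b_{z_0}-u)
\]
is therefore a supersolution in $Q^-_{1/4}(z_0)\cap\{u>0\}$. It is nonnegative on the part of the parabolic boundary where $u\le\delta_0$. On the rest $\theta$ is bounded below, so it is nonnegative there too if $L$ is large. Evaluating at $z_0$ gives the first claim.

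If $u_r(x,t)\ge\delta$, then $u_r>0$ in $Q_{2\rho}(x,t)$ with $\rho=\rho(\delta)$. There $F(D^2u_r,r\,\cdot)\ge c_\circ$, so $|\nabla u_r|\ge c\rho$ somewhere in $B_\rho(x)\times\{t-\rho^2\}$. At that point $\partial_tu_r\ge c\rho r/L$, and Harnack's inequality concludes.
\end{proof}

Thus $u$ is nondecreasing in the directions $(e,\sigma)$ with $\sigma\ge L|e|$. Hence $\{u>0\}=\{t>\tau(x)\}$ near the origin, with $\tau$ Lipschitz. For small $s>0$, the level set $\{u=s\}$ is a smooth graph $t=T_s(x)$ over a fixed ball, with $|\nabla T_s|\le L$. As $s\downarrow0$, $T_s\downarrow\tau$.

\subsection{A maximum principle for the Hessian}
We treat two kinds of functions $v$ together.
\begin{itemize}
\item[(I)] $v=u_r$, considered in $\{u_r>0\}$. Here we set $\beta\equiv1$ and $\e=0$.
\item[(II)] $v$ solves $v_t-F(D^2v,rx)=f(rx)\beta(v)$, where $\beta(s)=1-(1-s/\e)_+^6$, and $v,v_t\ge0$.
\end{itemize}
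We assume $|v|+|\nabla v|+|D^2v|+\theta\le C_0$, and let
\[
\cL=\partial_t-F_{ij}(D^2v,rx)\partial_{ij}-f(rx)\beta'(v).
\]
The zeroth order coefficient is nonnegative. For unit vectors $\xi\in\R^{n+1}$,
\begin{equation}\label{id}
\begin{gathered}
\cL\theta=0,\qquad\cL(-\theta^2)\ge c|\nabla\theta|^2,\qquad|\cL v_n|\le Cr,\\
\cL(\e-v)\ge c_\circ,\qquad\cL v_{\xi\xi}\ge2m_{ik}v_{ik\xi}-Cr^2.
\end{gathered}
\end{equation}
Here $m_{ik}=O(r)$ is the derivative of $F_{ik}(X,rx)$ along $\xi$ at fixed $X$. The fourth inequality uses the convexity of $F$ and $\beta(v)+\beta'(v)(\e-v)\ge1$. The last uses the convexity of $F$ and $(\beta')^2\le2|\beta''|$, which gives $f\beta''v_\xi^2+2f_\xi\beta'v_\xi\ge-Cr^2$.

Let $P,R$ be constant symmetric $(n+1)\times(n+1)$ matrices and let $\gamma>0$. If $P=0$ we also allow $\gamma=0$, and omit the term $|P|^2/\gamma$ below. Put
\[
\cB=\theta P+v_nR,\qquad Y=\gamma\theta^2-\lambda_{\min}(\DD v+\cB),\qquad Y_0=\big(\lambda_{\min}(\DD v)\big)_- .
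\]

\begin{lem}\label{visc}
If $\psi$ touches $Y$ from above at $\bar z$, then at $\bar z$
\[
\cL\psi\le Cr\big(|\nabla\psi|+|R|\big)+Cr^2\big(1+Y_0+\gamma\theta^2+|P|^2/\gamma\big).
\]
\end{lem}
\begin{proof}
The function $\Phi(z,\xi)=v_{\xi\xi}+\xi\cdot\cB\xi+(\psi-\gamma\theta^2)|\xi|^2$ is nonnegative, and vanishes at some $(\bar z,\bar\xi)$ with $|\bar\xi|=1$. There $\Phi_t\le0$, and the Hessian of $\Phi$ in $(x,\xi)$ is nonnegative.

Choose the $n\times n$ matrix $E=O(r)$ with $2F_{ij}E_{kj}=m_{ik}$. Evaluate the Hessian on the vectors $(e_i,Ee_i)$ and contract with $F_{ij}$. This gives
\[
\cL\Phi\le m_{ik}\Phi_{x_i\xi_k}+Cr^2\max_{k,l\le n}|\Phi_{\xi_k\xi_l}| .
\]
At the point in question, for $i,k,l\le n$,
\begin{align*}
\Phi_{x_i\xi_k}&=2v_{ik\bar\xi}+O\big((|P|+\gamma\theta)|\nabla\theta|+|R|+|\nabla\psi|\big),\\
\Phi_{\xi_k\xi_l}&=O(1+Y_0+|P|\theta+|R|).
\end{align*}
On the other hand, \eqref{id} yields
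\[
\cL\Phi\ge2m_{ik}v_{ik\bar\xi}+\cL\psi+c\gamma|\nabla\theta|^2-Cr|R|-Cr^2 .
\]
The third derivatives cancel, and Young's inequality absorbs the terms containing $|\nabla\theta|$.
\end{proof}

In the next two statements we assume $Y_0\le C_0$. In case (I) we also assume $Y_0\le K\theta$; this case is used only after Proposition \ref{conv} has been proved.

\begin{lem}\label{comp}
There is $c_2>0$ with the following property. Let $\mathcal C\subset Q_1$ be a cylinder with $z_0$ on its top, let $\eta>0$ and $r\le c_2$. Let $\zeta\ge0$ satisfy $\zeta(z_0)=0$ and $\zeta_t-\cM^+(D^2\zeta)\ge-c_\circ\eta/2$. Suppose that
\[
r|\nabla\zeta|+r|R|+r^2(1+\gamma\theta^2+|P|^2/\gamma)\le c_2\eta\quad\text{in }\mathcal C,
\]
and that $\DD v+\cB\ge(\gamma\theta^2+\eta v-\zeta)I$ on $\partial_p\mathcal C$. Then $\DD v+\cB\ge-\eta\e I$ at $z_0$.
\end{lem}
\begin{proof}
Let $\psi=\zeta+\eta(\e-v)$. Then $Y\le\psi$ on $\partial_p\mathcal C$. In case (I), also $\limsup Y\le0\le\psi$ at the free boundary. If $k=\sup(Y-\psi)$ were positive, $\psi+k$ would touch $Y$ from above. But $\cL(\psi+k)\ge c_\circ\eta/2$, which contradicts Lemma \ref{visc} for small $c_2$. So $Y(z_0)\le\eta\e$.
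\end{proof}

\begin{cor}\label{ap}
There is $C_1$ with the following property for small $r$. Let $\theta\le M$ in $Q_1$ and $\eta\ge C_1(r|P|M+r^2)$. Suppose that $\DD v+\theta P\ge-\eta I$ in $Q_1$, and $\DD v+\theta P\ge C_1\eta I$ in $Q_1\cap\{v\ge\delta_0\}$. Then $\DD v+\theta P\ge-C_1\eta\e I$ in $Q_{1/2}$.
\end{cor}
\begin{proof}
Use Lemma \ref{comp} in $Q^-_{1/4}(z_0)$ with $R=0$, $\gamma=\eta/M^2$, $\eta'=2\eta/\delta_0$ in place of $\eta$, and $\zeta=\eta'b_{z_0}$. On the parabolic boundary, $\gamma\theta^2+\eta'v-\zeta$ is at most $-\eta$ where $v\le\delta_0$, and at most $C_1\eta$ elsewhere.
\end{proof}

\subsection{Semiconcavity of the melting time}
\begin{prop}\label{conv}
There is $K$ such that $\DD u\ge-K\theta I$ in $\{u>0\}$ near the origin.
\end{prop}
\begin{proof}
\emph{Step 1: penalization.} Let $v^\e$ solve $v_t-F(D^2v,x)=f\beta(v)$ in $Q_{3/4}$, with $v^\e=u$ on the parabolic boundary. Since $u$ is a subsolution and $u+\e$ is a supersolution, $v^\e$ exists and $u\le v^\e\le u+\e$. Comparison with time translates gives $v^\e_t\ge0$. Moreover $v^\e\in C^{7,\alpha}_p$ locally, and $v^\e\to u$ smoothly inside $\{u>0\}$.

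Given $z\in Q_{1/2}$, let $d^2=u(z)+\e$. Since $|\nabla u|\le C\sqrt u$, we have $|u-u(z)|\le d^2/4$ in $Q_{cd}(z)$. If $u(z)\ge2\e$, then $\beta(v^\e)=1$ there. Otherwise $d^2\le3\e$, and $\beta(d^2\,\cdot)$ is uniformly Lipschitz. In both cases, interior estimates for the rescaling of $v^\e/d^2$ bound $|D^2v^\e(z)|+v^\e_t(z)$ independently of $\e$.

\emph{Step 2: $Y_0$ is bounded independently of $\e$.} The function $\theta^\e=v^\e_t$ is a bounded nonnegative subsolution for $\partial_t-\cM^+$. At the points given by Lemma \ref{known}(2), we have $\theta^\e_t\ge-\kappa$ and $|\nabla\theta^\e|\le C(1+\kappa)$. Since
\[
Y_0\le C\big(1+|\nabla\theta^\e|+(\theta^\e_t)_-\big),
\]
$Y_0$ is bounded in $L^p$ near the origin for some $p>0$.

By Lemma \ref{visc} with $P=R=0$ and $\gamma=0$,
\[
\partial_tY_0-\cM^+(D^2Y_0)\le C|\nabla Y_0|+C(1+Y_0)
\]
in the viscosity sense where $Y_0>0$. Squaring absorbs the gradient term, so $e^{-C't}\max\{Y_0,1\}^2$ is a subsolution for $\partial_t-\cM^+$. Lemma \ref{known}(1) now gives $Y_0\le C_0$ near the origin, and we may take $C_0\ge1$. In particular the $v^\e$ are uniformly semiconvex in $t$. As $\theta$ is continuous, $\theta^\e\to\theta$ uniformly there.

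\emph{Step 3.} Rescale $v^\e$ by a small fixed $r$; the bound $Y_0\le C_0$ persists. Apply Corollary \ref{ap} with $\eta=C_0$, $M=2M(r)$ and $P=(C'/r)I$. By Lemma \ref{grad}, the hypothesis on $\{v\ge\delta_0\}$ holds for small $\e$, with $C'$ large and independent of $r$. The condition $\eta\ge C_1(2C'M(r)+r^2)$ holds for small $r$, because $M(r)\to0$. Let $\e\to0$ and scale back.
\end{proof}

Differentiating $u(x,T_s(x))=s$ twice gives $\partial_{ee}T_s=-u_{\xi\xi}/\theta$ with $\xi=(e,\partial_eT_s)$. Hence $D^2T_s\le K(1+L^2)I$. Letting $s\to0$ and enlarging $K$, we conclude that
\begin{equation}\label{sc}
\tau-K|x|^2\ \text{ is concave},\qquad e^{Kt}\theta\ \text{ is nondecreasing in }t .
\end{equation}
Note that Proposition \ref{conv} holds for $u_r$ with the same $K$.

\section{Uniqueness of blow-ups}\label{uni}
We work in a neighbourhood where the estimates of Section \ref{semi} hold. We move the origin to a point with $0\in\partial^+\tau(0)$, so that $\tau(x)\le K|x|^2$. Constants in this section are locally uniform in this point. For a small fixed $r_0$, set
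\[
N(r)=\sup_{r\le s\le r_0}(r/s)^{3/2}M(s).
\]
Then $cr\le M(r)\le N(r)\le C|\log r|^{-\e_\circ}$, and $r^{-3/2}N(r)$ is nonincreasing.

\begin{prop}\label{exp}
There is $p=\frac12x\cdot Ax$, with $A\ge0$ and $F(A,0)=-f(0)$, such that $|u-p|\le Cr^2|\log r|^{-\e_\circ}$ in $Q_r$. If $A$ has rank one, then $|u-p|\le Cr^2N(r)$ in $Q_r$.
\end{prop}
\begin{proof}
\emph{Step 1: unconstrained solutions.} Let $h_r$ solve $h_t-F(D^2h,x)=f$ in $Q_r$, with $h_r=u$ on $\partial_pQ_r$. As $u$ is a supersolution, $h_r\le u$. Hence $h_r\le h_{r/2}$ in $Q_{r/2}$.

Let $R_0=\sqrt{K+3}$. The function $u(x,t+(K+2)r^2)$ is positive in $Q_r$, so it solves the same equation as $h_r$. It exceeds $u$ by at most $(K+2)r^2M(R_0r)$. By comparison,
\[
0\le u-h_r\le(K+2)r^2M(R_0r).
\]
By convexity of $F$, $u-h_r$ is a subsolution in $\{u>0\}$ of the linearized equation solved by $\theta$. It vanishes on $\partial_pQ_r$, while $\theta=0$ on $\{u=0\}$. Thus
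\begin{equation}\label{key}
0\le u-h_r\le(K+2)r^2\big(M(R_0r)-\theta\big)\quad\text{in }Q_r .
\end{equation}

\emph{Step 2: summable increments.} Let $r_j=2^{-j}r_0/R_0$ and
\[
g_j=h_{r_{j+1}}-h_{r_j},\qquad\delta_j=M(R_0r_j)-M(r_j/4)+r_j^2 .
\]
Let $(x_j,t_j)$ maximize $\theta$ on $\overline Q_{r_j/4}$. By \eqref{sc}, $\theta(x_j,r_j^2/8)\ge M(r_j/4)-Cr_j^2$. So \eqref{key} gives $g_j(x_j,r_j^2/8)\le Cr_j^2\delta_j$.

Now $g_j\ge0$ solves a linear uniformly parabolic equation, whose coefficients are smooth with scale-invariant interior bounds. By the Harnack and Schauder estimates, every derivative $D$ of order $d$ satisfies
\[
|Dg_j|\le C_d\,r_j^{2-d}\delta_j\quad\text{in }Q_{r_j/8}.
\]
By telescoping, $\sum_{j\ge k}\delta_j\le CN(r_k)$.

\emph{Step 3: expansion.} The Taylor polynomials of order two of $h_{r_k}$ at the origin therefore converge to a polynomial $p$. For $r=r_k$, the $k$-th one differs from $p$ by $O(r^2N(r))$ in $Q_r$. For $d\ge3$,
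\[
|Dh_r|\le C+C\sum_{j<k}r_j^{2-d}M(R_0r_j)\quad\text{in }Q_{r/4}.
\]
For $d=4$ this is $O(r^{-2}N(r))$, and for $d=3$ it is $O(r^{-1}|\log r|^{-\e_\circ})$. Together with \eqref{key}, we obtain
\begin{equation}\label{cub}
u=p+p_3+O(r^2N(r))\quad\text{in }Q_{r/4}.
\end{equation}
Here $p_3$ is the part of order three of the Taylor polynomial of $h_r$, and it is $O(r^2|\log r|^{-\e_\circ})$ in $Q_r$. Since $u\ge0$ and $u(0,t)=0$ for $t\le0$, we get $p=\frac12x\cdot Ax$ with $A\ge0$. The equation for $h_r$ at the origin gives $F(A,0)=-f(0)$.

\emph{Step 4: rank one.} Say $\ker A=\{x_n=0\}$. We show that all coefficients of $p_3$ are $O(N(r)/r)$. For the monomials $tx_i$ this follows from \eqref{cub} and $0\le\theta\le N(r)$.

For unit $e\perp e_n$, take second differences in \eqref{cub} and use $u_{ee}\ge-KN(r)$. This gives $\partial_{ee}p_3\ge-CN(r)$ in $B_{r/8}$. As $\partial_{ee}p_3$ is linear, the bound is two-sided. This controls the monomials containing at least two of the variables $x'$.

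Finally, differentiate the equation for $h_r$ at the origin, first in $x_i$ for $i<n$ and then in $x_n$. Since $F_{nn}\ge c$, this controls first $x_ix_n^2$ and then $x_n^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Semiconcavity is \eqref{sc}. If $0\in\partial^+\tau(x_0)$, the point is singular by Proposition \ref{exp}. Otherwise, $\partial^+\tau(x_0)$ is a compact convex set missing $0$, so $\tau$ has a positive directional derivative at $x_0$. Being Lipschitz, $\tau$ exceeds $\tau(x_0)$ in an open truncated cone with vertex $x_0$. Every blow-up then vanishes on an open set, and the point is regular. Finally, \eqref{quad} follows from $\tau(y)\le\tau(x)+K|x-y|^2$ and symmetry.
\end{proof}

When $A$ has rank one, we rotate and multiply $u$ by a constant so that $p=x_n^2/2$. We write $\bar F_{ij}=F_{ij}(A,0)$ and $\nu=\bar Fe_n$.

\begin{lem}\label{lip}
Let $p=x_n^2/2$. On each $Q_R$, the functions $w_r=(u_r-p)/N(r)$ are bounded, Lipschitz, and semiconcave along $\nu$, uniformly for small $r$. Moreover, for some $\alpha\in(0,1)$,
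\begin{equation}\label{dec}
N(\ell)\le C(\ell/s)^\alpha N(s)\quad\text{for small }\ell\le s .
\end{equation}
\end{lem}
\begin{proof}
On $Q_R$ we have $|w_r|\le C$, $0\le\partial_tw_r\le C$, and $\partial_{ee}w_r\ge-C$ for unit $e\perp e_n$. Convexity of $F$ and the equation give $\bar F_{ij}\partial_{ij}w_r\le C$. The matrix $\bar F-\nu\otimes\nu/\bar F_{nn}$ is nonnegative and annihilates $e_n$. Hence $\partial_{\nu\nu}w_r\le C$. These one-sided bounds give the Lipschitz bound.

Since $w_r(0,t)=0$ for $t\le0$, we get $\int_{-3/4}^{-1/2}\partial_tw_r(x,t)\,dt\le C|x|$. So, for a small fixed $\delta$, $\partial_tw_r\le\frac12$ on half of $B_\delta\times(-\frac34,-\frac12)$. The weak Harnack inequality for the supersolution $1-\partial_tw_r\ge0$ gives $M(r/2)\le(1-c)N(r)$. Thus
\[
N(r/4)\le\max\{2^{-3/2}N(r),M(r/2)\}\le(1-c)N(r),
\]
and \eqref{dec} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
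The expansion is Proposition \ref{exp}. Let $E$ be the projection of a compact piece of $\Sigma$, and let $\omega(r)=|\log r|^{-\e_\circ}$. If $x,y\in E$ and $r=|x-y|$, then by \eqref{quad} the polynomials at $x$ and $y$ both approximate $u(\cdot,\tau(x))$ in $B_r(x)$ up to $Cr^2\omega(r)$.

Whitney's theorem \cite[Chapter VI]{St} gives $\varphi\in C^{2,\omega}$ with $\nabla\varphi=0$ and $D^2\varphi=A_{(x,\tau(x))}$ on $E$. Near a point of $\pi(\Sigma_m)$, the implicit function theorem places $E$ in an $m$-dimensional $C^{1,\omega}$ manifold. By \eqref{quad} and Whitney's theorem again, $\tau|_E$ extends to a $C^{1,1}$ function. Its graph over that manifold is the desired covering. By \eqref{quad}, the map $x\mapsto(x,\tau(x))$ is Lipschitz on $E$ for the parabolic distance, which gives the measure bound.

The set $\Sigma_{n-1}$ is closed. On it, Proposition \ref{exp} and \eqref{dec} allow $\omega(r)=r^\alpha$. This proves (2).
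\end{proof}

\section{Analysis of the top stratum}\label{top}
From now on $n\ge2$. A unit vector $e$ is an \emph{accumulation direction} at $x_0\in\pi(\Sigma)$ if $e$ or $-e$ is a limit of $(x_k-x_0)/|x_k-x_0|$, with $x_k\in\pi(\Sigma)$ and $x_k\to x_0$. By \eqref{quad} and Proposition \ref{exp}, such directions lie in $\ker A$. We define
\[
\Sigma^\infty=\{z\in\Sigma_{n-1}:\text{ all unit vectors of $\ker A_z$ are accumulation directions}\},
\]
and $\Sigma^*=\Sigma\setminus\Sigma^\infty$. In this section the origin belongs to $\Sigma^\infty$ and $p=x_n^2/2$. We write $H=\{x_n=0\}$ and $\cL_0=\partial_t-\bar F_{ij}\partial_{ij}$.

\subsection{Second blow-ups}
Any sequence $r_j\to0$ has a subsequence along which $r_j/N(r_j)$ converges and $w_{r_j}\to q$ locally uniformly in $\R^{n+1}$. We call $q$ a \emph{second blow-up}. Off $H$ the convergence is smooth, and
\[
\cL_0q=\lim\frac{r_j}{N(r_j)}\,\big(\nabla_xF(A,0)+\nabla f(0)\big)\cdot x .
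\]
Moreover $q\ge0$ on $H$, $q(0,t)=0$ for $t\le0$, and $0\le q_t\le R^{3/2}$ in $Q_R$ for $R\ge1$.

\begin{lem}\label{nonzero}
We have $N(r)\le CM(r)$ for small $r$, and no second blow-up is independent of $t$ in $\{t<0\}$.
\end{lem}
\begin{proof}
Suppose that $q_t\equiv0$ for $t<0$. For $h>0$, the function $u(x,t+h)-u(x,t)$ is a subsolution for $\partial_t-\cM^+$, and so is $q(x,t+h)-q(x,t)$. The latter has polynomial growth and vanishes for $t<-h$, hence everywhere. By \eqref{sc}, $\partial_tu_r\le2(u_r(x,t+1)-u_r(x,t))$. Therefore $M(r_j)/N(r_j)\to0$. So it suffices to prove the first claim.

Let $E(r)=r^{-3/2}M(r)$, and call $r$ \emph{good} if $M(r)=N(r)$. Since $E(r)\to\infty$ as $r\to0$, there are arbitrarily small good radii. We claim that, for some $\rho>0$, every small good $r$ satisfies $\max_{[\rho r,r]}E\ge2E(r)$. If not, some second blow-up along good radii has $q_t\le2\rho^{3/2}$ in $Q_\rho$ for all $\rho<1$. Hopf's lemma on each side of $H$ forces $q_t\equiv0$ for $t<0$. By the first paragraph, this is impossible along good radii.

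A point where this maximum is attained is good and lies in $[\rho r,2^{-2/3}r]$. Iterating, every small $s$ has a good radius $r'\in[\rho s,s]$. Then $N(s)\le\rho^{-3/2}M(r')\le\rho^{-3/2}M(s)$.
\end{proof}

For a unit vector $e\perp e_n$ in $\R^n$, let $\Pi=I-e\otimes e$, acting on $\R^{n+1}$. The next lemma says that $\tau$ is not strictly concave in any direction of $H$, even along parabolas.

\begin{lem}\label{acc}
There are no constants $\mu>0$, $\kappa\in\R$, $K'>0$ such that
\begin{equation}\label{strict}
\DD u+\kappa u_n\,e\otimes e\ge\theta\,(\mu\,e\otimes e-K'\Pi)\quad\text{in $\{u>0\}$ near the origin.}
\end{equation}
\end{lem}
\begin{proof}
Up to changing the sign of $e$, there are points $x_k=s_ke+y_k\in\pi(\Sigma)$ with $s_k\downarrow0$, $y_k\perp e$ and $|y_k|=o(s_k)$. Join $0$ to $x_k$ by the curve
\[
x(s)=se+\frac s{s_k}y_k+\frac\kappa2s(s-s_k)e_n,\qquad0\le s\le s_k .
\]
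Let $\varphi(s)=T_\delta(x(s))$ and $\xi=(\dot x,\dot\varphi)$. Then $u_{\xi\xi}+\kappa u_n+\theta\ddot\varphi=0$. For large $k$, \eqref{strict} gives $\ddot\varphi\le-\mu/2+K'\dot\varphi^2$. So $e^{-K'\varphi}$ is convex, uniformly in $\delta$. Letting $\delta\to0$, we see that $e^{-K'\tau(x(s))}$ is strictly convex.

Both endpoints are singular, so $0\in\partial^+\tau$ there. Hence the derivative of this function is $\ge0$ at $0^+$ and $\le0$ at $s_k^-$, a contradiction.
\end{proof}

\begin{lem}\label{trace}
Every second blow-up vanishes on $H\cap\{t\le0\}$.
\end{lem}
\begin{proof}
Fix $e\perp e_n$. Let $\mu$ be the supremum of the real numbers for which \eqref{strict} holds with $\kappa=0$ and some $K'$. By Proposition \ref{conv} and Lemma \ref{acc}, $-K\le\mu\le0$. Off $H$, the function $Z=q_{ee}-\mu q_t$ is nonnegative and $\cL_0Z=0$.

Suppose that $Z\not\equiv0$ in both sets $\{\pm x_n>0,\ t<0\}$. Then $Z>0$ off $H$ after some negative time. Multiplying the $r_j$ by a small constant and using Lemma \ref{nonzero}, we may assume $Z\ge3\sigma>0$ on $\overline Q_1\cap\{x_n^2\ge\delta_0\}$. Write $r=r_j$ and $N=N(r)$. Choose $0<\varsigma\le\sigma$ with $2C_1\varsigma\le\sigma$, and set
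\[
P=-(\mu+\varsigma)\,e\otimes e+K''\frac Nr\,\Pi .
\]
Since \eqref{strict} holds for $\mu-\varsigma$, we have $\DD u_r+\theta P\ge-2\varsigma NI$ in $Q_1\cap\{u_r>0\}$, for $K''$ and $j$ large.

On $Q_1\cap\{u_r\ge\delta_0\}$, smooth convergence and Lemma \ref{grad} give
\[
\DD u_r+\theta P\ge N\big(\DD q-(\mu+\varsigma)q_t\,e\otimes e+cK''\Pi-o(1)I\big)\ge\sigma NI
\]
for $K''$ and $j$ large. Indeed, the $(e,e)$ entry in the bracket is at least $2\sigma-o(1)$. Also $r|P|N+r^2=o(N)$. Corollary \ref{ap} with $\eta=2\varsigma N$ yields $\DD u_r+\theta P\ge0$ in $Q_{1/2}\cap\{u_r>0\}$. Scaling back, \eqref{strict} holds for $\mu+\varsigma$, contrary to the definition of $\mu$.

Hence $q_{ee}=\mu q_t\le0$ for $t<0$ on at least one side of $H$. By continuity, $s\mapsto q(se,t)$ is concave for $t\le0$. It is nonnegative and vanishes at $s=0$, so it vanishes identically.
\end{proof}

\subsection{Separation into two sheets}
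Let $G^\pm(x',y,t)$ be defined for $0\le\pm y\le2$, with small $C^3$ norm. The associated \emph{model} consists of the Legendre transforms
\[
W^\pm(x,t)=\max_{0\le\pm y\le2}\big(x_ny-\tfrac12y^2-yG^\pm(x',y,t)\big),\qquad|x_n|\le\tfrac32 .
\]
Its \emph{gap} is $\Gamma=(G^+-G^-)|_{y=0}$. The function $W^\pm$ is $C^{1,1}$ and convex in $x_n$, and it is positive exactly where $\pm x_n>\pm G^\pm(x',0,t)$. In that set, omitting the signs, the maximum is attained at $y=W_n$, and
\begin{equation}\label{leg}
W_t=-yG_t,\qquad W_{\xi\xi}=-yG_{\bar\xi\bar\xi}+\frac{(\xi_n-(yG)_{y\bar\xi})^2}{1+(yG)_{yy}} .
\end{equation}
Here $\bar\xi$ is the $(x',t)$ part of $\xi\in\R^{n+1}$. Also $W^++W^-=p-x_nG+O(\|G\|_{C^3}^2)$, where $G=G^\pm(x,t)$ for $\pm x_n\ge0$.

The \emph{residual} of the model at scale $r$ is $W_t-F(D^2W,rx)-f(rx)$ in $\{W>0\}$. It is a smooth function of $x',y,r$ and of the derivatives of $G$ of order at most two. In the variables $(x',y,t)$ it equals
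\begin{equation}\label{res}
-\cL_0(yG)-r\big(\nabla_xF(A,0)+\nabla f(0)\big)\cdot(x',y)+O(\|G\|_{C^3}^2+r^2).
\end{equation}

\begin{lem}\label{trap}
There is $C_2$ such that the following holds for small $r,\delta$ and $\sigma=C_2\delta$. Let $v\ge0$ solve the obstacle problem at scale $r$ in $Q^-_{1/4}(z_0)$, where $|x_0\cdot e_n|\le1$. Consider a model whose residual is at most $\delta$ in absolute value.
\begin{enumerate}
\item If $\Gamma\ge2\sigma$ and $v\le W^++W^-+\delta$ in this cylinder, then
\[
v(z_0)\le W^+(z_0+\sigma e_n)+W^-(z_0-\sigma e_n).
\]
The same holds with $W^-$ and the condition on $\Gamma$ omitted.
\item If $v\ge W^+-\delta$ in this cylinder, then $v(z_0)\ge W^+(z_0-\sigma e_n)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $W^\pm\le C|W^\pm_n|$, convexity in $x_n$ gives $W^\pm(z\pm\sigma e_n)\ge(1+c\sigma)W^\pm(z)$. Let $W_\sigma$ be the sum of these two translates, whose positivity sets are disjoint. Put
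\[
\Psi=(1-C_*\delta)W_\sigma+C_*\delta\,b_{z_0}\ge0 .
\]
As $F$ is convex and $F(O,\cdot)=0$, in $\{W_\sigma>0\}$ we have
\[
\Psi_t-F(D^2\Psi,rx)\ge(1-C_*\delta)(f-\delta-Cr\sigma)-C_*\delta c_\circ/2\ge f
\]
for $C_*$ large and $r$ small. The inequality $\Psi_t-F(D^2\Psi,rx)\ge f$ also holds a.e. in $\{W_\sigma=0\}$. If $C_2$ is a large multiple of $C_*$, then $\Psi\ge W^++W^-+\delta$ on the parabolic boundary. Hence $v\le\Psi$, which proves (1).

For (2), use $(1+C_*\delta)W^+(\cdot-\sigma e_n)-C_*\delta b_{z_0}$. By the same computation it is a subsolution where it is positive.
\end{proof}

\begin{prop}\label{flat}
There is $\e_0>0$ with the following property. Let $v\ge0$ solve the obstacle problem at scale $r$ in $Q_3^-$, with $|v-\frac12(x_n)_+^2|\le\e$ and $r\le\e\le\e_0$. Then $v=W^+$ for $|x'|\le2$, $|x_n|\le\frac32$, $-4\le t\le0$, where $\|G^+\|_{C^k}\le C_k\e$ for every $k$.
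\end{prop}

This is a quantitative form of the smoothness of regular free boundaries. We prove it in the appendix.

We say that the scale $r$ is \emph{$a$-separated}, where $0<a<1$, if $u_r$ vanishes on the graph of a continuous function $x_n=\phi(x',t)$ with $|\phi|<1$, defined for $|x'|<4$ and $-16\le t\le-a$.

In that case the restrictions of $u_r$ to the two sides of the graph, extended by zero, are solutions. They are $CN(r)$-close to $\frac12(x_n)_\pm^2$. By Proposition \ref{flat}, for small $r$ we have $u_r=W^++W^-$ for $-4\le t\le-a$, where the functions $G_r^\pm$ of the model have $C^k$ norm at most $C_kN(r)$. Let $\Gamma_r$ be the gap.

The functions $G^\pm(x',y,t)=rG^\pm_r(x'/r,y/r,t/r^2)$ are determined by the Legendre transform of $u(x',\cdot,t)$, so they do not depend on $r$. If $\ell$ is $a$-separated and $D$ is a derivative of order $d$, then
\begin{equation}\label{bd}
|DG^\pm|\le C_dN(\ell)\ell^{1-d}\quad\text{for }|x'|,|y|\le2\ell,\ \ -4\ell^2\le t\le-a\ell^2,
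\end{equation}
with $C_d$ independent of $a$.

\begin{lem}\label{start}
For each $a\in(0,1)$, all small scales are $a$-separated. Moreover $\partial_t\Gamma_r(0,-1)\le-cN(r)$ for small $r$.
\end{lem}
\begin{proof}
Let $q$ be a second blow-up along $r_j$, and write $N=N(r_j)$. By Lemma \ref{trace}, for $t\le0$ it is smooth up to $H$ from each side. By the Liouville theorem in a half-space, $q_t=\sigma^\pm|x_n|$ for $\pm x_n>0$ and $t\le0$. By Lemma \ref{nonzero}, $\sigma:=\sigma^++\sigma^->0$.

Let $G_0^\pm=-q(x',y,t)/y$. Its gap $\Gamma_0=q_n(x',0^-,t)-q_n(x',0^+,t)$ is nonnegative, because $q$ is semiconcave along $\nu$. Since $\partial_t\Gamma_0=-\sigma$, we get $\Gamma_0\ge\sigma|t|$.

By \eqref{res}, the model associated with $NG_0^\pm$ has residual $o(N)$. It differs from $u_{r_j}$ by $o(N)$, and its gap is at least $\sigma aN$ for $t\le-a$. By Lemma \ref{trap}(1), for large $j$ the function $u_{r_j}$ vanishes on the graph through the middle of the gap for $t\le-a$. By the $C^k$ bounds, $G_{r_j}^\pm/N\to G_0^\pm$ smoothly there. So $\partial_t\Gamma_{r_j}(0,-1)/N\to-\sigma$. Every sequence of radii has such a subsequence, and both claims follow.
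\end{proof}

We now upgrade this to a power rate.

\begin{prop}\label{power}
There is $\vartheta>0$ such that every small scale $r$ is $r^\vartheta$-separated.
\end{prop}
\begin{proof}
Let $J=11/\alpha$. We prove the following for small $a$ and $r$:
\begin{quote}
if all scales $\ell\le r$ are $a$-separated and $s\le a^Jr$, then $s/32$ is $a^{3/2}$-separated.
\end{quote}
Starting from Lemma \ref{start}, we can then iterate with $a_{k+1}=a_k^{3/2}$ and $\rho_{k+1}=a_k^{J+1}\rho_k$. All scales below $\rho_k=\rho_0(a_k/a_0)^{2(J+1)}$ are $a_k$-separated, which proves the proposition.

Write $N=N(s)$. By \eqref{dec}, $cs\le N\le a^{10}$. Below, constants do not depend on $a$.

\emph{Step 1: $G_s$ is almost quadratic.} Let $D$ have order $d$, and expand $DG$ in $t$ up to degree three. We use \eqref{bd} at each time $t=-a\ell^2$. The remainder between the times $-a\ell_2^2$ and $-a\ell_1^2$ is at most
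\[
Ca^4\int_{\ell_1}^{\ell_2}N(\ell)\ell^{-d}\,d\ell .
\]
For $d\ge3$, expand from the time $-ar^2$ and use $N(\ell)\le(\ell/s)^{3/2}N$. On the domain of $G_s^\pm$ this gives
\begin{equation}\label{third}
|DG_s^\pm|\le C\big((s/r)^{1/2}+a^4\big)N\le Ca^4N\qquad(d\ge3).
\end{equation}

Extend $G_s^\pm$ to $-a\le t\le0$ by its Taylor polynomial of degree four in $t$ at $t=-a$. The residual of the extended model vanishes at $t=-a$ together with its first three time derivatives, and its fourth time derivative is $O(N)$. So the residual is $O(a^4N)$.

For $d\le1$, \eqref{bd} gives $DG(0,0,t)\to0$ as $t\uparrow0$. Expanding from the time $-as^2$ and using \eqref{dec}, we find that the extended functions satisfy $DG_s^\pm(0,0,0)=O(a^4N)$.

Let $B=D^2_{x'}\Gamma_s(0,-a)$. By these bounds and Lemma \ref{start}, the gap of the extended model satisfies
\begin{equation}\label{gap}
\Gamma_s(x',t)\ge cN|t|+\tfrac12x'\cdot Bx'-Ca^4N\qquad(|x'|\le2,\ -4\le t\le0).
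\end{equation}

\emph{Step 2: a barrier.} Let $\varrho=(|x|^2-\frac14)_+$ and
\[
\cG=\sum_{i=0}^4C_*^i\,(t+a)^i\varrho^{11-2i}\quad\text{in }\overline B_1\times[-a,a].
\]
For $C_*$ large, the time derivative of each term dominates the Hessian of the preceding one. Hence $\cG_t-\cM^+(D^2\cG)\ge-Ca^4$. Also $\cG\ge0$, $\cG=0$ for $|x|\le\frac12$, and $\cG\ge c$ for $|x|=1$.

\emph{Step 3: $B\ge-a^3NI$.} Suppose instead that $e\cdot Be<-a^3N$ for some unit vector $e\perp e_n$. Let $\kappa=\frac12\partial_{ee}(G_s^++G_s^-)(0,0,-a)$, so that $|\kappa|\le CN$. By \eqref{third}, on both sides and at time $-a$,
\[
y(\kappa-\partial_{ee}G_s)=|y|\big(-\tfrac12e\cdot Be+O(a^4N)\big)\ge\tfrac14a^3N|y| .
\]
At this time $y=\partial_nu_s$. By Lemma \ref{grad} and \eqref{leg}, $s|y|/L\le\theta\le CN|y|$. Set
\[
R=\kappa\,e\otimes e,\qquad P=-c_3a^3\,e\otimes e+C_3\frac N{a^3s}\,\Pi,\qquad\cB=\theta P+\partial_nu_s\,R,
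\]
with $c_3$ small and $C_3$ large. All other second derivatives of $G_s$ are $O(N)$. So \eqref{leg} and Young's inequality give
\[
(u_s)_{\xi\xi}+\xi\cdot\cB\xi\ge\tfrac1{16}a^3N|y||\bar\xi|^2+\tfrac12\big(\xi_n+O(N|\bar\xi|)\big)^2\ge ca^3N|y||\xi|^2
\]
in $(B_1\times\{-a\})\cap\{u_s>0\}$. With $\eta=c'a^3N$, $\gamma=c'a^3/N$ and $c'$ small, the right-hand side is at least $(\gamma\theta^2+\eta u_s)|\xi|^2$.

Proposition \ref{conv} gives $\DD u_s+\cB\ge-CNI$ in all of $\overline Q_1\cap\{u_s>0\}$. So the boundary inequality of Lemma \ref{comp} holds on the cylinders $B_1\times(-a,t_0]$, $t_0<a$, with $\zeta=CN\cG$.

The other hypotheses hold for small $a$. Indeed, $\zeta_t-\cM^+(D^2\zeta)\ge-Ca^4N$, and
\[
s|\nabla\zeta|+s|R|+s^2(1+\gamma\theta^2+|P|^2/\gamma)\le CsN+Ca^{-9}N^3\le Ca^{10}N .
\]
Therefore $\DD u_s+\cB\ge0$ in $(B_{1/2}\times(-a,a))\cap\{u_s>0\}$. Scaling back gives \eqref{strict} with $\mu=c_3a^3>0$, contradicting Lemma \ref{acc}.

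\emph{Step 4: conclusion.} By \eqref{gap} and Step 3, $\Gamma_s\ge ca^2N$ for $t\le-a^2$. Let $W=W^++W^-$ be the extended model. We have $u_s=W$ for $t\le-a$, and $|u_s-W|\le CN$. The function
\[
W+CN\cG+C'a^4N(t+a)
\]
is a nonnegative supersolution in $B_1\times(-a,-a^2]$, lying above $u_s$ on the parabolic boundary. Hence $u_s\le W+Ca^4N$ in $B_{1/2}\times[-4,-a^2]$.

Apply Lemma \ref{trap}(1) with $\delta=Ca^4N$, which is much smaller than the gap. It shows that $u_s$ vanishes on the graph through the middle of the gap, for $|x'|\le\frac18$ and $-1\le t\le-a^2$. Thus $s/32$ is $1024a^2$-separated, and $1024a^2\le a^{3/2}$.
\end{proof}

\begin{cor}\label{cones}
For some $\rho>0$, the function $\tau$ is smooth, with bounded derivatives of every order, in each of the cones $\{\pm x_n>|x|/4\}\cap B_\rho$. At the vertex, $\nabla\tau$ tends to $\mp\sigma^\pm e_n$ for some $\sigma^\pm>0$.
\end{cor}
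\begin{proof}
Let $g^\pm=G^\pm|_{y=0}$ and let $D$ have order $d$. By Proposition \ref{power} and \eqref{bd}, at the time $t=-\ell^{2+\vartheta}$ we have
\[
|\partial_t^jDg^\pm|\le C\ell^{1-d-2j}\quad\text{for }|x'|\le\ell .
\]
Expand $Dg^\pm$ in $t$ to degree $j-1$, from a fixed small negative time $-t_1$. The remainder is at most $C\int_0^1\ell^{\vartheta j-d}\,d\ell$, which is finite for large $j$. So all derivatives of $g^\pm$ are bounded in $\{|x'|^2\le-t\le t_1,\ t<0\}$.

By \eqref{bd}, $g^\pm$ and $\nabla_{x'}g^\pm$ tend to $0$ at the origin. By \eqref{leg} and Lemma \ref{grad}, $\mp\partial_tg^\pm\ge1/L$. For small $x$ in the corresponding cone, the equation $g^\pm(x',t)=x_n$ therefore has a unique solution $t$ in this region. The point $(x,t)$ lies on the free boundary, so $t=\tau(x)$. The implicit function theorem concludes.
\end{proof}

\section{Analysis of singular times}\label{times}
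It suffices to work in a neighbourhood as in Theorem \ref{T1}, since countably many of them cover $\Sigma$.

\begin{proof}[Proof of Theorem \ref{T3}]
(1) Fix $k\ge2$. By Corollary \ref{cones}, $\pi(\Sigma^\infty)$ is a countable union of sets $E$ of the following kind. There are a unit vector $e$ and $\rho>0$ such that $\operatorname{diam}E\le\rho/10$ and, for each $x_0\in E$:
\begin{itemize}
\item the derivatives of $\tau$ up to order $k+1$ are bounded by $1/\rho$ in the two cones $\{\pm(x-x_0)\cdot e>|x-x_0|/2\}\cap B_\rho(x_0)$;
\item the two limits of $\nabla\tau$ at $x_0$ are nonzero and point in opposite directions.
\end{itemize}
For each sign, the union of these cones coincides near $E$ with the region on one side of a Lipschitz graph. By Stein's extension theorem \cite[Chapter VI]{St}, there are $\tau^\pm\in C^k(\R^n)$ that agree with $\tau$ on these unions near $E$.

On $E$ we have $\tau^+=\tau^-=\tau$, and $\nabla\tau^+$ is parallel to $\nabla(\tau^+-\tau^-)\ne0$. So $E$ lies in a $C^k$ hypersurface contained in $\{\tau^+=\tau^-\}$, and consists of critical points of the restriction of $\tau^+$ to it. The critical values of a $C^k$ function of $n-1$ variables are $\cH^{(n-1)/k}$-null \cite[3.4.3]{Fe}. Since $k$ is arbitrary, (1) follows.

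(2) Let $z=(x_0,t_0)\in\Sigma^*$. There is a two-dimensional subspace $V$ containing no accumulation direction at $x_0$. If $\operatorname{rank}A_z\ge2$, take $V$ in the range of $A_z$. Otherwise, take the span of the range and of a direction of $\ker A_z$ that is not an accumulation direction.

Thus $\pi(\Sigma)\setminus\{x_0\}$ misses a truncated open cone around $x_0+V$. We may take the plane, the opening and the radius from fixed countable families. A set of small diameter whose points share these three data is a Lipschitz graph over a subset of $V^\perp\simeq\R^{n-2}$. Now use \eqref{quad}.
\end{proof}

The last ingredient is a standard density argument; a similar one is used for mean curvature flow in \cite{CM}.

\begin{lem}\label{dens}
Let $d\ge1$, let $E\subset\R^d$ be bounded, and let $g:E\to\R$ satisfy $|g(x)-g(y)|\le C|x-y|^2$. Then $\cH^{d/2}(g(E))=0$. If $d\ge2$, then also $\cH^{d-2}(g^{-1}(t))=0$ for almost every $t$.
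\end{lem}
\begin{proof}
We may assume that $E$ is compact. Fix an integer $k$. Consider the maximal dyadic cubes of side $\ell\le1/k$ all of whose $k^d$ congruent subcubes meet $E$. They are disjoint and cover the density points of $E$. Chaining through adjacent subcubes shows that $g$ oscillates by at most $Ck(\ell/k)^2=C\ell^2/k$ on each of them.

The rest of $E$ is Lebesgue null, so it is covered by cubes of arbitrarily small total volume, on which the oscillation is at most $C\ell^2$. We obtain a cover of $E$ by cubes of sides $\ell_i\le1/k$, with oscillations $o_i$, such that
\[
\sum_io_i^{d/2}+\sum_i\ell_i^{d-2}o_i\le Ck^{-1/2}.
\]
As $k\to\infty$, the first sum gives the first claim. The second sum bounds the integral in $t$ of $\sum\ell_i^{d-2}$, taken over the cubes that meet $g^{-1}(t)$. Fatou's lemma gives the second claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
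The times of $\Sigma^\infty$ form a set of dimension zero. If $n=2$, then $\Sigma^*$ is countable. If $n\ge3$, apply Lemma \ref{dens} with $d=n-2$ to the time components of the maps in Theorem \ref{T3}(2). For $n\le4$ we have $(n-2)/2\le1$, so $|S|=0$. At times outside $S$, the free boundary is smooth by Theorem \ref{AK}.
\end{proof}

\appendix
\section{Flat solutions}
\begin{proof}[Proof of Proposition \ref{flat}]
We combine an improvement of flatness in the style of \cite{DS} with the Legendre transform of \cite{KN}. Here, free boundary points are boundary points of the sets $\{v(\cdot,t)>0\}$. By Lemma \ref{trap}, they lie in $\{|x_n|\le C\e\}$, and every vertical line contains one. Move one of them to the origin. Let $\mathcal A$ be the smooth hypersurface of vectors $b$ near $e_n$ such that $F(b\otimes b,0)=-f(0)$. The functions $\frac12(b\cdot x+d)_+^2$, with $b\in\mathcal A$ and $d$ small, are models with residual $O(r)$.

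\emph{Step 1.} We claim that there is $\rho\in(0,\frac18)$ with the following property. If $b\in\mathcal A$ and $|v-\frac12(b\cdot x)_+^2|\le\e$ in $Q_1^-$, with $r\le\e$ small, then
\[
|v-\tfrac12(b'\cdot x)_+^2|\le\rho^{5/2}\e\quad\text{in }Q_\rho^-
\]
for some $b'\in\mathcal A$ with $|b'-b|\le C\e$.

Indeed, Lemma \ref{trap} gives
\[
\tfrac12(b\cdot x-C\e)_+^2\le v\le\tfrac12(b\cdot x+C\e)_+^2\quad\text{in }Q_{1/2}^- .
\]
Consider any sequence of such solutions with $\e\to0$. By these bounds and interior estimates, along a subsequence $b\to\bar b$ and $(v-\frac12(b\cdot x)_+^2)/\e\to q$ uniformly in $Q^-_{1/4}$. The limit vanishes for $\bar b\cdot x\le0$. In the other half-space it solves the equation linearized at $\bar b\otimes\bar b$, with a linear right-hand side vanishing at $0$. By boundary regularity,
\[
q=(\bar b\cdot x)_+(d+b''\cdot x)+O(|x|^3+|t|^{3/2}).
\]
The equation at the origin says that $b''$ is tangent to $\mathcal A$ at $\bar b$. So, for some $b'=b+\e b''+o(\e)$ in $\mathcal A$,
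\[
|v-\tfrac12(b'\cdot x+\e d)_+^2|\le C\rho^3\e\quad\text{in }Q^-_{2\rho}.
\]
The origin is a free boundary point, so Lemma \ref{trap}, rescaled to $Q^-_{2\rho}$, gives $|d|\le C\rho^2$. We may therefore drop $d$ at the cost of enlarging $C$. Choosing $\rho$ with $C\rho^3<\rho^{5/2}$ proves the claim.

\emph{Step 2.} Iterating, at each free boundary point $z_0$ we find a vector $b(z_0)=e_n+O(\e)$ such that, for all small $\rho$,
\[
\big|v-\tfrac12(b(z_0)\cdot(x-x_0))_+^2\big|\le C\e\rho^{5/2}\quad\text{in }Q_\rho^-(z_0).
\]
By Lemma \ref{trap} at each scale, the free boundary is a $C^{1,1/2}_p$ graph. Now apply interior estimates in cylinders whose radius is comparable to their distance from the graph. They show that $v-\frac12x_n^2$ has $C^{2,1/2}_p$ norm at most $C\e$ in the closure of $\{v>0\}$, in a slightly smaller cylinder.

\emph{Step 3.} Take $y=v_n$ as a new variable, and set $\psi(x',y,t)=x_ny-v-\frac12y^2$. Then $\psi=0$ on $\{y=0\}$, and $\psi$ has $C^{2,1/2}_p$ norm at most $C\e$ in $\{y\ge0\}$. It solves the smooth equation obtained by setting the residual to zero, with $\psi$ in place of $yG$. By \eqref{res}, this equation is uniformly parabolic near $\psi=0$, and its inhomogeneous term is $O(r)$.

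Differentiate in $x'$ and $t$, apply the boundary Schauder estimates, and recover the derivatives in $y$ from the equation. Inductively, $\|\psi\|_{C^k}\le C_k\e$. The function $G^+=\psi/y$ has the required properties.
\end{proof}

\end{document}
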